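\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[letterpaper,hmargin=1.3in,vmargin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\sgn}{sgn}

\title{Smaller grid embeddings of 3-polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every 3-polytope with $n$ vertices can be realized with integer coordinates of size $O(5.29^n)=O(2^{2.41n})$. The best previous bound was $O(147.71^n)=O(2^{7.21n})$. For polytopes without a triangular face we obtain $O(3.42^n)$. For all simplicial and all simple 3-polytopes we show that a grid of polynomial size suffices. The general bound comes from realizations whose coordinates are sums of minors of one matrix, so that a single determinant clears all denominators. The polynomial bounds come from a choice of edge weights for which Tutte's embedding of a triangulation has no small face.
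\end{abstract}

\section{Introduction}

\paragraph{Problem Setting.}
By the theorem of Steinitz~\cite{St}, every 3-connected planar graph $G$ is the graph of a convex 3-polytope, and $G$ determines the combinatorial type of this polytope. The vertices can always be placed at integer points. We ask how large their coordinates must be in terms of the number $n$ of vertices. The question appears as Problem~4.16 in Ziegler's book~\cite{Z}.

\paragraph{Related Work.}
Onn and Sturmfels~\cite{OS} proved the bound $n^{O(n^3)}$. Richter-Gebert~\cite{RG} reduced it to $2^{O(n^2)}$, and to $2^{O(n)}$ when there is a triangular face. The first singly exponential bound for all 3-polytopes, $O(188^n)$, is due to Rib\'o Mor, Rote and Schulz~\cite{RRS}. Let $\mathcal T(G)$ denote the number of spanning trees of $G$. Up to polynomial factors, their grid has size $\mathcal T(G)^2$, $\mathcal T(G)^3$ or $\mathcal T(G)^5$, according to whether the smallest face has three, four or five edges. Buchin and Schulz~\cite{BS} sharpened the estimates for $\mathcal T(G)$ and thereby lowered the bound to $O(147.71^n)$. To our knowledge this has remained the best general result.

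For simplicial polytopes the best bound was $O(27.94^n)$~\cite{BS,RRS}. Pak and Wilson~\cite{PW} realize them on a $4n^3\times 8n^5\times(500n^8)^n$ grid, and their third dimension is subexponential for certain triangulations. Polynomial grids are known for stacked polytopes (Demaine and Schulz~\cite{DS}) and for their duals (Igamberdiev and Schulz~\cite{IS}). The latter paper also transfers polynomial bounds from simplicial polytopes of bounded degree to their duals.

\paragraph{Lower Bounds.}
The best known lower bound is $\Omega(n^{3/2})$. It comes from the area of a convex lattice polygon with many vertices~\cite{A}.

\paragraph{Two Dimensions.}
Schnyder~\cite{Sc} draws triangulations on a grid of linear side length, but such drawings need not be projections of polytopes. Tutte's drawings~\cite{T} with an outer triangle are such projections, but their faces can be exponentially small. Edge weights that spread the vertices in one direction are studied in~\cite{CEG,S11}. We will need weights that control areas.

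\paragraph{Results.}
In Section~\ref{sec:general} we realize every 3-polytope on a grid of size $n^5\,\mathcal T(G)$. In Section~\ref{sec:poly} we obtain polynomial grids for all simplicial and all simple 3-polytopes. The following table compares the bounds.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
\hline\hline
class of 3-polytopes & previous bound~\cite{BS,RRS} & new bound\\
\hline\hline
all & $O(147.71^n)$ & $O(5.29^n)$\\
smallest face a triangle & $O(27.94^n)$ & $O(5.29^n)$\\
smallest face a quadrilateral & $O(39.87^n)$ & $O(3.42^n)$\\
smallest face a pentagon & $O(147.71^n)$ & $O(2.72^n)$\\
simplicial & $O(27.94^n)$ & $O(n^{216})$\\
simple & $2^{O(n)}$ & $n^{O(1)}$\\
\hline
\end{tabular}
\end{center}

If there is a triangular face, the general bound uses the polytope of~\cite{RG,RRS}, and only the analysis of its denominators is new. Otherwise we apply a construction of Lov\'asz~\cite{L} to the dual graph. This construction was used for grid embeddings in~\cite{IS}; our contribution is the matrix to which it is applied. For simplicial polytopes we follow the plan of Demaine and Schulz~\cite{DS}: find a liftable drawing with large faces, lift it, and round. The new step is to find such a drawing for an arbitrary triangulation.

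\paragraph{Remark:}
The bound for general 3-polytopes is still exponential, and we do not decide whether a polynomial grid always suffices. The degrees of the polynomial bounds have not been optimized.

\section{Liftings and Linkages}\label{sec:tools}

In this section $H$ is a 3-connected plane graph whose outer face is a triangle with vertices $1,2,3$ in counterclockwise order. Let $B=\{1,2,3\}$, and let $I$ be the set of interior vertices. Every interior edge $ij$ carries a weight $\omega_{ij}=\omega_{ji}>0$.

A \emph{generalized Laplacian} is a matrix $M$, indexed by the vertices, with $M_{ij}=-\omega_{ij}$ for the interior edges, zeros in all other off-diagonal positions, and an arbitrary diagonal. The \emph{Laplacian} $L$ is the one whose rows sum to zero. We write $M[J]$ for the principal submatrix indexed by $J$; the empty matrix has determinant~$1$. The matrix $L[I]$ is positive definite. Whenever $M[I]$ is invertible, there are unique vectors $\bu_i\in\R^3$ with
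\begin{equation}\label{eq:u}
\bu_i=\be_i\quad(i\in B),\qquad\qquad \sum_j M_{ij}\bu_j=\mathbf 0\quad(i\in I),
\end{equation}
where $\be_1,\be_2,\be_3$ is the standard basis.

\begin{defn}[Linkage]
A \emph{linkage} from a triple $(i,j,k)$ of distinct vertices is a union $S$ of three vertex-disjoint paths that start at $i,j,k$ and end in $B$. A path may consist of one vertex. The three endpoints, in this order, form a permutation of $B$, whose sign is denoted by $\sgn(S)$. The product of the edge weights of $S$ is denoted by $\omega(S)$.
\end{defn}

A linkage uses interior edges only. The next identity is a variant of the all-minors matrix tree theorem~\cite{C} and of Fomin's identity~\cite{F}.

\begin{lem}[Linkage Lemma]\label{lem:link}
For distinct vertices $i,j,k$,
\[
\det M[I]\cdot\det(\bu_i,\bu_j,\bu_k)=\sum_S \sgn(S)\,\omega(S)\,\det M[I\setminus V(S)],
\]
where $S$ ranges over the linkages from $(i,j,k)$.
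\end{lem}
\begin{proof}
Obtain $N$ from $M$ by replacing rows $1,2,3$ with the unit rows that have their $1$ in columns $i,j,k$, respectively. Obtain $U$ from the identity matrix by replacing the first three entries of each row $v$ with $\bu_v^T$. Then $\det U=1$. By~\eqref{eq:u}, the product $NU$ is block triangular with diagonal blocks $(\bu_i,\bu_j,\bu_k)^T$ and $M[I]$. So the left side equals $\det N$.

A permutation that contributes to $\det N$ maps $1,2,3$ to $i,j,k$. Following it from $i,j,k$ until $B$ is reached gives a linkage $S$, and the rest of it is a permutation of $I\setminus V(S)$. On $V(S)$ it arises from the permutation of $B$ defined by $S$ by inserting $|E(S)|$ interior vertices into the cycles. Its sign there is $\sgn(S)(-1)^{|E(S)|}$, and the product of the corresponding entries is $(-1)^{|E(S)|}\omega(S)$. Grouping the permutations by $S$ gives the formula.
\end{proof}

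\begin{lem}\label{lem:sign}
Let $i,j,k$ be distinct vertices of an interior face in counterclockwise order. There is a linkage from $(i,j,k)$. Every such linkage has sign $+1$ and contains an interior vertex.
\end{lem}
\begin{proof}
Existence follows from Menger's theorem. Join a new vertex inside the face to $i,j,k$, and a new vertex in the outer face to $1,2,3$. A linkage extends to three non-crossing paths between the new vertices. Hence it preserves the counterclockwise order, and its permutation is a cyclic shift, which is even. Two faces share at most two vertices, so $\{i,j,k\}\ne B$.
\end{proof}

We use two known ways to turn the vectors $\bu_i$ into a polytope. The first applies to $M=L$. In this case the coordinates of each $\bu_i$ sum to $1$. Dropping the first coordinate gives points $\p_i\in\R^2$ with $\p_1=(0,0)$, $\p_2=(1,0)$, $\p_3=(0,1)$. This is the \emph{Tutte embedding} for the weights $\omega$. If square brackets denote twice the signed area of a triangle, then
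\begin{equation}\label{eq:area}
[\p_i,\p_j,\p_k]=\det(\bu_i,\bu_j,\bu_k).
\end{equation}

\begin{prop}[Tutte, Maxwell--Cremona; see~\cite{T,RG,RRS}]\label{prop:lift}
The Tutte embedding is a plane drawing of $H$ with strictly convex faces. There are affine functions $h_f$ for the interior faces $f$, one of them zero, such that
\begin{equation}\label{eq:lift}
h_f(\p)-h_g(\p)=\omega_{ij}\,[\p_i,\p_j,\p]
\end{equation}
whenever $f$ lies to the left and $g$ to the right of an interior edge directed from $i$ to $j$. They are the pieces of a convex function $h$ on the outer triangle. The points $(\p_i,h(\p_i))$ are the vertices of a 3-polytope with graph $H$.
\end{prop}

On the outer triangle the brackets in~\eqref{eq:lift} have absolute value at most $1$, and there are fewer than $2|V(H)|$ faces. Since $h$ is convex and one of its pieces is zero,
\begin{equation}\label{eq:height}
0\le h<2|V(H)|\qquad\text{if all weights are at most }1.
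\end{equation}

The second way realizes the dual graph $H^*$. For a face $f$, possibly the outer one, let $K_f$ be the cone spanned by the vectors $\bu_i$ of its vertices.

\begin{prop}[Lov\'asz~\cite{L}; see also~\cite{IS}]\label{prop:dual}
Suppose that each $K_f$ is a pointed three-dimensional cone whose facets correspond to the edges of $f$, and that these cones cover $\R^3$ and have disjoint interiors. Let a point $\bw_f$ be given for every face. Suppose that, whenever $f$ and $g$ share an edge $ij$, the vector $\bw_f-\bw_g$ is a nonzero normal of the plane spanned by $\bu_i,\bu_j$ and points to the side of $K_f$. Then the points $\bw_f$ are the vertices of a 3-polytope with graph $H^*$.
\end{prop}
\begin{proof}
Let $f\ne g$. A segment from a generic $\bx\in K_f$ to a generic point of $K_g$ passes through the cones of successively adjacent faces $f=f_0,\dots,f_s=g$. The function $\langle\bw_{f_a}-\bw_{f_{a+1}},\cdot\,\rangle$ is positive on the whole part of the segment before the corresponding crossing, and so at $\bx$. Summing gives $\langle\bw_f,\bx\rangle>\langle\bw_g,\bx\rangle$. Thus $\bw_f$ is a vertex of the convex hull whose normal cone contains $K_f$. As the cones cover $\R^3$, the normal cone equals $K_f$. Its facets correspond to the edges at $\bw_f$.
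\end{proof}

\section{The Grid Embedding Algorithm for General Polytopes}\label{sec:general}

Let $G$ be a 3-connected planar graph with $n$ vertices. Throughout this section all weights are~$1$.

\subsection{The Rational Embedding}

\subsubsection*{Case 1: $G$ has a triangular face}
We take $H=G$ with this face as the outer face, put $M=L$, and use the polytope of Proposition~\ref{prop:lift}.

\subsubsection*{Case 2: $G$ has no triangular face}
By Euler's formula, $G$ has a vertex of degree three, and its number of faces is $m\le n-2$. We take $H=G^*$, which has $m$ vertices, with the triangle dual to this vertex as the outer face.

The subgraph $H'$ induced by $I$ is connected, because it arises from a 3-connected plane graph by deleting the vertices of a face (see~\cite{RRS}). Let $L'$ be the ordinary Laplacian matrix of $H'$, with the degrees in $H'$ on its diagonal, and let $t=\mathcal T(H')$. Fix a vertex $r\in I$. We choose the diagonal of $M$ so that
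\[
M[I]=L'-\tfrac1m E_{rr},
\]
where $E_{rr}$ has a $1$ in position $(r,r)$ and zeros elsewhere.

\begin{lem}\label{lem:minors}
We have $\det M[I]=-t/m$. For every proper subset $J$ of $I$, the number $m\det M[J]$ is an integer, and $0<\det M[J]\le\det L'[J]$.
\end{lem}
\begin{proof}
If $r\notin J$, then $M[J]=L'[J]$. If $r\in J$, then
\[
\det M[J]=\det L'[J]-\tfrac1m\det L'[J\setminus\{r\}].
\]
Together with the matrix tree theorem this gives all claims except positivity. Let $\varphi\in\R^I$ be nonzero and supported on $J\ne I$. Then $\varphi^TL'\varphi>0$. The Cauchy--Schwarz inequality along a path from $r$ to $I\setminus J$ gives $\varphi_r^2\le(|I|-1)\,\varphi^TL'\varphi$. Since $|I|-1<m$, the matrix $M[J]$ is positive definite.
\end{proof}

In particular, \eqref{eq:u} defines vectors $\bu_i$. They will be the facet normals of our polytope.

\begin{lem}\label{lem:negative}
For $i\in I$, every coordinate of $\bu_i$ lies strictly between $-m^2$ and $0$.
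\end{lem}
\begin{proof}
By symmetry we consider only the first coordinate, $\det(\bu_i,\bu_2,\bu_3)$. A linkage from $(i,2,3)$ is given by a path $Q$ in $H'$ from $i$ to a neighbor $k$ of vertex $1$. Such paths exist, and all these linkages have sign $+1$. By Lemmas~\ref{lem:link} and~\ref{lem:minors},
\[
0<-\det(\bu_i,\bu_2,\bu_3)\le\frac mt\sum_k\sum_Q\det L'[I\setminus V(Q)].
\]
The last determinant counts the spanning trees of $H'$ that contain $Q$. A spanning tree contains exactly one path from $i$ to $k$, so each inner sum equals $t$. There are fewer than $m$ choices for $k$.
\end{proof}

\begin{lem}\label{lem:fan}
The cones $K_f$ satisfy the hypothesis of Proposition~\ref{prop:dual}.
\end{lem}
\begin{proof}
Traverse each face boundary with the face on the left. For any three vertices $i,j,k$ of a face in this cyclic order,
\begin{equation}\label{eq:negdet}
\det(\bu_i,\bu_j,\bu_k)<0.
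\end{equation}
For interior faces this follows from Lemmas~\ref{lem:link}, \ref{lem:sign} and~\ref{lem:minors}. For the outer face the order is $1,3,2$, and the determinant is $-1$.

So for each edge $ij$ of $f$, the linear function $\det(\bu_i,\bu_j,\cdot\,)$ is negative at all other generators of $K_f$. The sum of these functions is negative at every generator. Hence $K_f$ is pointed, and its facets correspond to the edges of $f$.

Regard $H$ as drawn on a sphere. Map every face $f$ homeomorphically onto the intersection of $K_f$ with the unit sphere, consistently along the edges. By~\eqref{eq:negdet}, all faces are mapped with the same orientation. Therefore all generic points have the same number of preimages, namely the absolute value of the degree of the map. An interior face misses some $a\in B$, and by Lemma~\ref{lem:negative} its cone lies in the halfspace $x_a\le0$. Thus the open positive orthant is covered by the outer face only, and the number of preimages is one.
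\end{proof}

We now define the vertices. Put $\bw_f=\mathbf 0$ for one interior face, and require
\begin{equation}\label{eq:w}
\bw_f-\bw_g=\bu_j\times\bu_i
\end{equation}
whenever $f$ lies to the left and $g$ to the right of an interior edge directed from $i$ to $j$. Around an interior vertex $i$ these differences sum to $M_{ii}\bu_i\times\bu_i=\mathbf 0$. So~\eqref{eq:w} defines $\bw_f$ consistently for all interior faces. For $a\in B$, the points $\bw_f$ of all interior faces at $a$ have the same $a$-th coordinate, because $\bu_a=\be_a$. We use these three numbers as the coordinates of the point $\bw_0$ of the outer face.

\begin{lem}
The points $\bw_f$ are the vertices of a 3-polytope with graph $G$.
\end{lem}
\begin{proof}
We check the remaining hypothesis of Proposition~\ref{prop:dual}. For an interior edge as in~\eqref{eq:w} and a third vertex $k$ of $f$, we have $\langle\bw_f-\bw_g,\bu_k\rangle=-\det(\bu_i,\bu_j,\bu_k)>0$.

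By cyclic symmetry it suffices to treat the boundary edge $12$. Let $f$ and $g$ be the interior faces at the edges $12$ and $13$. Then $\bw_0-\bw_f=\lambda\be_3$, where $\lambda$ is the third coordinate of $\bw_g-\bw_f$. Going around vertex $1$ gives $\bw_g-\bw_f=\sum_k\bu_k\times\be_1$, where $k$ ranges over the interior neighbors of $1$. The third coordinate of $\bu_k\times\be_1$ is minus the second coordinate of $\bu_k$. So $\lambda>0$ by Lemma~\ref{lem:negative}, as required.
\end{proof}

\subsection{Scaling to Integrality}

The expressions in~\eqref{eq:lift} and~\eqref{eq:w} are quadratic in the solution of a linear system. Clearing denominators before lifting, as in~\cite{RG,RRS}, therefore costs the square of its determinant. But these expressions are minors, and the Linkage Lemma shows that the first power is enough.

\begin{lem}\label{lem:scale}
In Case~1 all vertex coordinates are multiples of $1/\det L[I]$. In Case~2 they are multiples of $1/t$.
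\end{lem}
\begin{proof}
By Lemma~\ref{lem:link}, and by Lemma~\ref{lem:minors} in Case~2, every determinant $\det(\bu_i,\bu_j,\bu_k)$ is such a multiple. The coordinates of $\bu_i$ and of $\bu_j\times\bu_i$ are determinants of this form, because $\be_1,\be_2,\be_3$ occur among the vectors. By~\eqref{eq:area} and~\eqref{eq:lift}, each height $h(\p_k)$ is a sum of such determinants. By~\eqref{eq:w}, so is each coordinate of each $\bw_f$.
\end{proof}

\subsection{Analysis of the Grid Size}

In Case~1, $\det L[I]$ counts the spanning forests with exactly one vertex of $B$ in each tree. Adding two fixed boundary edges turns them into distinct spanning trees, so $\det L[I]\le\mathcal T(G)$, as observed in~\cite{RRS}. Lemma~\ref{lem:scale} and~\eqref{eq:height} give the first bound.

\begin{thm}\label{thm:triangle}
Every 3-polytope with $n$ vertices, graph $G$ and a triangular face has a realization with integer coordinates
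\[
0\le x_i,y_i\le\mathcal T(G),\qquad 0\le z_i<2n\,\mathcal T(G).
\]
\end{thm}

In Case~2, a coordinate of $\bu_j\times\bu_i$ with $i,j\in I$ is the difference of two numbers between $0$ and $m^4$. If $i$ or $j$ lies in $B$, its absolute value is below $m^2$. Any two interior faces of $H$ are linked by fewer than $n$ steps~\eqref{eq:w}, and each coordinate of $\bw_0$ also occurs at an interior face. So the polytope fits into a cube of side length $n^5$. We scale it by $t\le\mathcal T(H)=\mathcal T(G)$ and translate it. Together with Theorem~\ref{thm:triangle} this proves the general bound.

\begin{thm}\label{thm:main}
Every 3-polytope with $n$ vertices and graph $G$ has a realization with integer coordinates
\[
0\le x_i,y_i,z_i\le n^5\,\mathcal T(G).
\]
\end{thm}

Buchin and Schulz~\cite{BS} proved that $\mathcal T(G)=O(5.2852^n)$ for planar graphs. For 3-connected planar graphs they obtained $O(3.4162^n)$ if no face is a triangle, and $O(2.7157^n)$ if no face is a triangle or a quadrilateral. Rounding up the bases absorbs the factor $n^5$.

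\begin{cor}
Every 3-polytope with $n$ vertices has a realization with integer coordinates of size $O(5.29^n)=O(2^{2.41n})$. The bound is $O(3.42^n)$ if there is no triangular face, and $O(2.72^n)$ if there is no quadrilateral face either.
\end{cor}

\section{Polynomial Grids for Simplicial and Simple Polytopes}\label{sec:poly}

Until Section~\ref{sec:simple}, $G=H$ is a plane triangulation with $n\ge4$ vertices. We cut $G$ recursively along paths, with logarithmic recursion depth. Paths that are used early receive large weights. We then bound the area of each face from below by a single term of the Linkage Lemma.

\subsection{The Decomposition}

We use the following results of Schnyder~\cite{Sc}. The interior edges can be directed and colored with $1,2,3$ so that every interior vertex has exactly one outgoing edge of each color, the boundary vertices have none, and the following holds. From an interior vertex $v$, the edges of color $a$ lead along a path $P_a(v)$ to the boundary vertex $a$. The three paths meet only in $v$. They divide the outer triangle into closed regions $R_a(v)$, where $R_a(v)$ meets $P_a(v)$ only in $v$. If $w\ne v$ is an interior vertex in $R_a(v)$, then $R_a(w)\subsetneq R_a(v)$; in particular, $v\notin R_a(w)$.

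Let $\{a,b,c\}=\{1,2,3\}$, and let $w\ne v$ be an interior vertex on $P_b(v)$. Then $P_a(w)\subseteq R_c(w)\subseteq R_c(v)\setminus\{v\}$, and so
\begin{equation}\label{eq:schnyder}
P_a(w)\cap P_c(v)=\emptyset .
\end{equation}

\begin{lem}\label{lem:mono}
A directed monochromatic path $Q$ has no chord. If $v$ is an interior vertex not on $Q$, then $Q$ misses one of the paths $P_1(v),P_2(v),P_3(v)$.
\end{lem}
\begin{proof}
Let $Q$ have color $a$. It contains at most one boundary vertex, so a chord is an interior edge $v\to w$, necessarily of a color $b\ne a$. As $w\notin P_a(v)$, the vertex $w$ precedes $v$ on $Q$. Then $v\in P_a(w)$, contrary to~\eqref{eq:schnyder}. For the second claim, suppose that $Q$ meets both paths from $v$ whose color is not $a$. Name the colors so that $Q$ visits a vertex $w$ of $P_b(v)$ before a vertex of $P_c(v)$. This contradicts~\eqref{eq:schnyder} again.
\end{proof}

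\begin{defn}[Cell, Split, String]
A \emph{cell} is a disk bounded by a cycle of $G$, together with a partition of this cycle into paths, its \emph{sides}. The initial cell is the outer triangle, with its edges as sides. A cell $C$ can be \emph{split} in two ways.
\begin{enumerate}
\item A \emph{star split} at a vertex $v$ inside $C$, the \emph{center}, cuts $C$ along the three paths $P_a(v)$, each taken up to its first vertex on $\partial C$.
\item A \emph{chord split} cuts $C$ along an edge that runs inside $C$ and has both ends on $\partial C$.
\end{enumerate}
The paths along which we cut are called \emph{strings}, and their ends on $\partial C$ are the \emph{feet} of the split. The sides of the three or two children of $C$ are the new strings and the pieces into which the feet cut the sides of $C$.
\end{defn}

Every side is a single edge or a directed monochromatic path. By Lemma~\ref{lem:mono}, no side contains all feet of a split. The next lemma uses fundamental cycles as separators, in the manner of Lipton and Tarjan~\cite{LT}.

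\begin{lem}\label{lem:depth}
The initial cell can be split recursively into single faces so that the depth $d$ of the recursion tree satisfies $2^d\le(3n)^{3.42}$.
\end{lem}
\begin{proof}
Let $C$ be a cell with $s\ge2$ faces. The edges of color $1$ that leave the vertices inside $C$ form a spanning tree of $C$ with $\partial C$ contracted to a point. The other edges inside $C$ are dual to a tree on the $s$ faces, of maximum degree at most three. Hence one of them, $e=(v\to w)$, divides this dual tree into two parts with at most $(2s+1)/3$ faces each. The parts are separated by $e$ and the initial pieces of $P_1(v)$ and $P_1(w)$ up to $\partial C$. (No piece is needed for an endpoint on $\partial C$.) We cover these edges by the strings of at most two splits.

If $w$ is inside $C$, we first perform the star split at $w$. If $v\in\partial C$, then $e$ is now a chord of a cell, and we split along it. If $v$ is inside $C$ and $w\in\partial C$, the star split at $v$ suffices. Suppose finally that both are inside $C$. Then $e$ has a color $b\ne1$; let $c$ be the third color. By~\eqref{eq:schnyder} and $P_b(w)\subset P_b(v)$, the path $P_1(v)$ avoids $P_b(w)$ and $P_c(w)$, and $v\notin P_1(w)$. So $v$ is inside a child of $C$, and we perform the star split at $v$. One of its strings is $e$. Its string of color $1$ ends on $\partial C$, or on the string of color $1$ from $w$, which then continues $P_1(v)$ up to $\partial C$.

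Each resulting cell lies in one of the two parts. Thus two levels of splits multiply $s-1$ by at most $2/3$. Initially $s<2n$, so $d\le2\lceil\log_{3/2}(2n)\rceil\le2\log_{3/2}(3n)$. Finally, $2/\log_2(3/2)<3.42$.
\end{proof}

We fix such a decomposition. The initial cell has depth $0$, and the \emph{level} of a string is the depth of the cell that it splits. The following auxiliary drawing will only serve to select linkages.

\begin{lem}\label{lem:straight}
$G$ has a plane straight-line drawing in which every cell is a strictly convex polygon whose edges are the sides of the cell. In particular, every string is a segment.
\end{lem}
\begin{proof}
We draw the cells from the top down. The feet of a split do not lie on one side. So a chord passes through the interior of the polygon, and the three feet of a star are not collinear. We place the center of a star at the barycenter of its feet, and draw its strings as segments with equally spaced vertices. In both cases the children are strictly convex polygons with the required edges.
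\end{proof}

It follows that the sides of the final cells are single edges. Every interior edge lies on exactly one string. Every interior vertex is either a center or an inner vertex of exactly one string.

\subsection{The Plane Embedding}

We assign masses to the sides that lie on strings. A new string has mass $1$ as a side of each of the two children that it bounds. When a split cuts a side into pieces, the mass of the side is divided equally among them; there are at most three pieces. In the end every interior edge $e$ is a side of two faces. Let $\mu(e)$ be the average of its two masses. Then $\mu(e)\ge3^{-d}$, and $\mu$ sums to $1$ along every string.

For an edge $e$ on a string of level $\ell$, we define its \emph{resistance} and its weight by
\[
\rho(e)=9^{\ell}\mu(e),\qquad \omega_e=1/\rho(e).
\]
We extend $\mu$ and $\rho$ additively to paths. A string of level $\ell$ has resistance $9^\ell$, and the ratio of any two weights is at most $27^d$.

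\begin{lem}[Area Lemma]\label{lem:area}
In the Tutte embedding for these weights, every interior face $f$ with vertices $i,j,k$ in counterclockwise order satisfies $[\p_i,\p_j,\p_k]\ge2^{-29d}$.
\end{lem}
\begin{proof}
Let $C_0\supset C_1\supset\dots\supset f$ be the cells that contain $f$. We call the splits of these cells, and their strings, \emph{active}. There are at most $3d$ active strings. Let $X_\ell$ be the union of the boundary edges and the active strings of level at most $\ell$. The ends of the active strings and the boundary vertices are \emph{marked}. The vertices of $f$ are marked, since they are ends of its sides.

For an active string $\pi$, let $\kappa(\pi)$ be the number of its marked inner vertices. They are exactly the points where sides contained in $\pi$ are cut by later active splits. Each split has at most three feet, so $\sum_\pi\kappa(\pi)\le3d$. Cutting a side at $q$ points divides its mass by $q+1\le2^q$. Hence every subpath $\gamma$ of $\pi$ between two distinct marked vertices satisfies
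\begin{equation}\label{eq:mass}
\mu(\gamma)\ge2^{-1-\kappa(\pi)}.
\end{equation}

\emph{Step 1: Choice of a linkage.}
We put tokens on $i,j,k$ and process the active splits in reverse order. Before level $\ell$ is processed, the following invariant holds. The tokens are on marked vertices of $X_\ell$ and are not collinear in the drawing of Lemma~\ref{lem:straight}. Their traces are disjoint paths that meet $X_\ell$ only in the current positions.

Consider in turn each active string $\pi$ of level $\ell$ that has a token on an inner vertex. Including its ends, $\pi$ carries at most two tokens. If it carries two, move them apart until they occupy the two ends; the line through them does not change. If it carries one, move it to an end that is not on the line through the other two tokens.

If afterwards a token is on the center of the split, move it along a string to a foot that is not on the line through the other two tokens. Such a foot exists because the center is the barycenter of the feet. No other token has used this string, since it would now be at one of its ends. If the token itself came along this string, we erase the part that it traversed twice. The invariant now holds for $\ell-1$.

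In the end the tokens occupy $B$. Their traces form a linkage $S$ with two properties.
\begin{enumerate}
\item[(a)] From a vertex of $S\cap X_\ell$, the path of $S$ to $B$ uses only strings of level at most $\ell$, and at most two of each level.
\item[(b)] For every string $\pi\not\subseteq S$, the edges of $\pi$ outside $S$ form one path, the \emph{gap} of $\pi$, with no inner vertex on $S$. If $\pi$ is active, the ends of the gap are marked. Otherwise the gap is all of $\pi$.
\end{enumerate}

\emph{Step 2: A determinant inequality.}
Let $W=V(S)\cap I$, and let $\tilde L$ be the Schur complement of $L[I\setminus W]$ in $L[I]$. By Lemma~\ref{lem:sign}, all terms in the Linkage Lemma are positive. Keeping only the term of $S$ gives
\begin{equation}\label{eq:oneterm}
[\p_i,\p_j,\p_k]\ge\frac{\omega(S)\det L[I\setminus W]}{\det L[I]}=\frac{\omega(S)}{\det\tilde L}.
\end{equation}

All functions below are zero on $B$. For $\varphi\in\R^W$, the value $\varphi^T\tilde L\varphi$ is the minimum of the energy $\sum_{vw}\omega_{vw}(\psi_v-\psi_w)^2$ over all extensions $\psi$ of $\varphi$ to $I$. Let $\varphi^TL_S\varphi$ be the part of the energy that comes from the edges of $S$. Since $S$ is a forest rooted in $B$, we have $\det L_S=\omega(S)$.

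We choose a particular extension $\psi$, which depends linearly on $\varphi$. Put $\psi=0$ at the centers that are not on $S$. Then go through the strings by increasing level, and interpolate along each gap linearly with respect to resistance. Let $\Delta_\gamma(\varphi)$ be the difference of $\psi$ between the ends of the gap $\gamma$. Every interior edge lies in $S$ or in exactly one gap, so
\[
\varphi^T\tilde L\varphi\le\varphi^TL_S\varphi+\sum_\gamma\frac{\Delta_\gamma(\varphi)^2}{\rho(\gamma)}.
\]
The determinant is monotone on positive definite forms. Moreover, for a matrix $A$ with columns $\ba_\gamma$, Hadamard's inequality gives $\det(\mathrm{Id}+AA^T)=\det(\mathrm{Id}+A^TA)\le\prod_\gamma(1+|\ba_\gamma|^2)$. We apply this in coordinates in which $L_S$ is the identity, and obtain
\begin{equation}\label{eq:product}
\frac{\det\tilde L}{\omega(S)}\le\prod_\gamma\Bigl(1+\frac{\|\Delta_\gamma\|^2}{\rho(\gamma)}\Bigr),
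\qquad\text{where }\|\Delta_\gamma\|=\max_{\varphi^TL_S\varphi\le1}|\Delta_\gamma(\varphi)|.
\end{equation}

\emph{Step 3: Estimating the product.}
Let $\varphi^TL_S\varphi\le1$. By the Cauchy--Schwarz inequality, $\varphi_v^2$ is at most the resistance of the path of $S$ from $v$ to $B$. For $v\in S\cap X_\ell$, property~(a) bounds this by $2(1+9+\dots+9^\ell)<\frac94\cdot9^\ell$. On $X_\ell$, and throughout the children of $C_\ell$ other than $C_{\ell+1}$, the values of $\psi$ are convex combinations of these values of $\varphi$ and of $0$. So every gap in these places satisfies $\|\Delta_\gamma\|^2\le9^{\ell+1}$.

By~\eqref{eq:mass}, the gap of an active string $\pi$ contributes a factor of at most $1+18\cdot2^{\kappa(\pi)}\le19\cdot2^{\kappa(\pi)}$ to~\eqref{eq:product}. Together the active strings contribute at most $38^{3d}$.

Every other string was created inside a child of some $C_\ell$ other than $C_{\ell+1}$. For fixed $\ell$ and $q\ge1$, there are at most $2\cdot3^q$ such strings of level $\ell+q$, and their gaps have resistance $9^{\ell+q}$. The contribution for this $\ell$ is therefore at most
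\[
\exp\Bigl(\sum_{q\ge1}2\cdot3^q\cdot\frac{9^{\ell+1}}{9^{\ell+q}}\Bigr)=e^9 .
\]
Since $38^3e^9<2^{29}$, the lemma follows from~\eqref{eq:oneterm} and~\eqref{eq:product}.
\end{proof}

\subsection{Lifting the Plane Embedding and Rounding}

We rescale the weights so that the largest is $1$. This does not change the embedding, and all weights are now at least $27^{-d}$. With $h$ from Proposition~\ref{prop:lift}, put $\bv_i=(\p_i,h(\p_i)/(2n))$. By~\eqref{eq:height}, these points lie in the unit cube. Let $ij$ be an interior edge with left face $ijk$ and right face $jil$. By~\eqref{eq:lift} and the Area Lemma,
\begin{equation}\label{eq:fold}
\det(\bv_j-\bv_i,\bv_k-\bv_i,\bv_l-\bv_i)
=\frac{\omega_{ij}\,[\p_i,\p_j,\p_k]\,[\p_j,\p_i,\p_l]}{2n}
\ge\varepsilon:=\frac{27^{-d}\,2^{-58d}}{2n}.
\end{equation}

Let $N=\lceil19/\varepsilon\rceil$, and round all coordinates to the nearest multiple of $1/N$. The entries of the difference vectors stay in $[-1,1]$ and change by at most $1/N$. So the determinants~\eqref{eq:fold} change by at most $18/N$, and the brackets of the faces by at most $4/N$. All of them stay positive.

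The points $\p_1,\p_2,\p_3$ have not moved, and every interior face is still positively oriented. By the degree argument of Lemma~\ref{lem:fan}, the rounded triangles tile the outer triangle. The rounded heights define a piecewise affine function that bends strictly upwards across every interior edge. This function is convex, and the triangles are its maximal domains of linearity. They form the lower facets of the convex hull, and the three boundary vertices span the only upper facet. Hence the rounded points realize $G$. We multiply them by $N$. By Lemma~\ref{lem:depth}, $N=O(n\,2^{62.76d})=O(n^{216})$.

\begin{thm}\label{thm:simplicial}
Every simplicial 3-polytope with $n$ vertices has a realization with integer coordinates of size $O(n^{216})$.
\end{thm}

\subsection{Simple Polytopes}\label{sec:simple}

Now let $G$ be the graph of a simple 3-polytope with $n$ vertices. Its dual $H$ is a triangulation with $m\le n$ vertices. We may assume that $n$ is large. The polar of a realization of $H$ has many different denominators. We remove them by perturbing its facet planes.

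Theorem~\ref{thm:simplicial} realizes $H$ with integer vertices $\bv_1,\dots,\bv_m$ of size $n^{O(1)}$. After scaling by $4$ and translating, the origin is the barycenter of four affinely independent vertices, and so an interior point. The side of a facet plane on which the origin or another vertex lies is given by a nonzero integer determinant. Hence there is a $\delta\le1$ with $1/\delta=n^{O(1)}$ such that changing the coordinates by at most $\delta$ preserves the combinatorial type and keeps the origin inside. By polarity,
\begin{equation}\label{eq:polar}
P=\{\bx\in\R^3:\langle\ba_i,\bx\rangle\le b_i\text{ for }i=1,\dots,m\}
\end{equation}
realizes $G$ whenever $b_i>0$ and $\|\lambda\ba_i/b_i-\bv_i\|_\infty\le\delta$ for a common $\lambda>0$. Each triangular face $ijk$ of $H$ gives a vertex of $P$, the intersection of the three corresponding planes.

Number the vertices of $H$ so that each has at most five earlier neighbors. A face of $H$ \emph{belongs} to its last vertex. Then at most five faces belong to any vertex. An integer vector is \emph{primitive} if its coordinates have no common prime factor. Let $\alpha=\lceil2n^5/\delta\rceil$.

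\begin{lem}\label{lem:normals}
There are $\ba_1,\dots,\ba_m\in\Z^3$ with $\|\ba_i-\alpha\bv_i\|_\infty\le n^5$ such that
\begin{enumerate}
\item any three or fewer of them are linearly independent;
\item every $\ba_i$ is primitive, and so is $\ba_i\times\ba_j$ for every edge $ij$;
\item for each $i$, the numbers $\det(\ba_i,\ba_j,\ba_k)$ of the faces $ijk$ that belong to $i$ are pairwise coprime.
\end{enumerate}
\end{lem}
\begin{proof}
Call a prime \emph{small} if it is at most $\log_2n$, and \emph{large} otherwise. The product $Q$ of the small primes is at most $4^{\log_2n}=n^2$. For the small primes we use a device from toric topology~\cite{DJ}. By the four color theorem~\cite{RSST}, $H$ has a proper coloring with the vectors $\be_1,\be_2,\be_3,\be_1+\be_2+\be_3$, any three of which form a basis of $\Z^3$. We make $\ba_i$ congruent to the color of $i$ modulo $Q$. Then no small prime violates property 2 or~3.

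We choose the vectors in order. Given the earlier ones, pick $\ba=\ba_i$ uniformly from its residue class in the box $\alpha\bv_i+[0,Qn^3)^3$. Its coordinates $\xi_1,\xi_2,\xi_3$ are independent, and each takes $n^3$ values. A proper subspace contains $\ba$ with probability at most $n^{-3}$, so property~1 fails with probability at most $1/n$. For the large primes we use the following simple case of Ekedahl's sieve~\cite{E}.

\emph{Claim. Let $\bx,\by$ be linearly independent primitive vectors of size $n^{O(1)}$. The probability that some large prime divides both $\langle\bx,\ba\rangle$ and $\langle\by,\ba\rangle$ is $O(1/\log\log n)$.}

A nonzero integer of size $n^{O(1)}$ has $O(\log n/\log\log n)$ large prime factors. Consider a linear congruence modulo a large prime $p$ in which some $\xi_c$ has a nonzero coefficient. It holds with probability at most $1/p+n^{-3}\le2/\log_2n$, even if the other two coordinates are fixed.

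Let $\bz=\bx\times\by$. We may assume that $z_1=x_2y_3-x_3y_2\ne0$. Since $\bx$ is primitive, the large prime factors of $z_1$ contribute $O(1/\log\log n)$ to the probability. Because $\bz\times\ba=\langle\bx,\ba\rangle\by-\langle\by,\ba\rangle\bx$, any other offending prime divides $R=z_1\xi_2-z_2\xi_1$. We have $R=0$ with probability at most $n^{-3}$. Fix $\xi_1,\xi_2$ with $R\ne0$. If a large prime factor $p$ of $R$ does not divide $z_1$, then $x_3$ or $y_3$ is nonzero modulo $p$. So $p$ offends with probability at most $2/\log_2n$ over the choice of $\xi_3$. This proves the claim.

We apply the claim at most $1+5+10$ times. The pair $\be_1,\be_2$ takes care of the primitivity of $\ba$. For an earlier neighbor $j$ we use two independent primitive vectors of polynomial size orthogonal to $\ba_j$. Indeed, if $p$ divides $\ba\times\ba_j$, then $\ba$ is a multiple of $\ba_j$ modulo $p$, and $p$ divides both scalar products. For two faces $ijk$ and $ij'k'$ that belong to $i$ we use $\ba_j\times\ba_k$ and $\ba_{j'}\times\ba_{k'}$. These are primitive and independent by properties 2 and 1 for the earlier vectors. For large $n$ the total failure probability is below $1$, so a suitable $\ba_i$ exists.
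\end{proof}

Let $D=n^{O(1)}$ bound the absolute values of the determinants in property~3, and let $\beta$ be a positive integer. We choose integers $b_i\in[\beta,\beta+D^5)$ in order. Let the face $ijk$ belong to $i$. Since $\ba_j\times\ba_k$ is primitive, the equations $\langle\ba_j,\bx\rangle=b_j$ and $\langle\ba_k,\bx\rangle=b_k$ have an integer solution $\bx_0$. The three planes meet in the point
\[
\bx_0+\frac{b_i-\langle\ba_i,\bx_0\rangle}{\det(\ba_i,\ba_j,\ba_k)}\;\ba_j\times\ba_k .
\]
It is integral if $b_i\equiv\langle\ba_i,\bx_0\rangle$ modulo $\det(\ba_i,\ba_j,\ba_k)$. There are at most five such conditions on $b_i$, with pairwise coprime moduli. The Chinese remainder theorem gives a solution in the required interval.

Finally, let $\lambda=\beta/\alpha$. Then
\[
\|\lambda\ba_i/b_i-\bv_i\|_\infty\le\frac\delta2+\frac{D^5}{\beta}\bigl(\|\bv_i\|_\infty+1\bigr),
\]
which is at most $\delta$ for a suitable $\beta=n^{O(1)}$. So the polytope~\eqref{eq:polar} realizes $G$ and has integer vertices. By Cramer's rule their size is $n^{O(1)}$.

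\begin{thm}\label{thm:simple}
There is an absolute constant $c$ such that every simple 3-polytope with $n$ vertices has a realization with integer coordinates of size $O(n^c)$.
\end{thm}

\section{An Example: the Cube}

The cube is the smallest polytope that falls under Case~2 of Section~\ref{sec:general}. Its dual $H$ is the graph of the octahedron, so $m=6$. Let $4,5,6$ be the vertices opposite to $1,2,3$. The graph $H'$ is a triangle, and $t=3$. With $r=4$, the solution of~\eqref{eq:u} is
\[
\bu_4=-(12,12,12),\qquad\bu_5=-\tfrac13(33,35,34),\qquad\bu_6=-\tfrac13(33,34,35).
\]
The product $\bu_5\times\bu_6=\frac13(23,-11,-11)$ has denominator $3$ rather than $9$, as Lemma~\ref{lem:scale} predicts. Starting from $\bw_{126}=\mathbf 0$, equation~\eqref{eq:w} gives
\begin{align*}
3\bw_{126}&=(0,0,0), & 3\bw_{246}&=(-35,0,33),\\
3\bw_{156}&=(0,-35,34), & 3\bw_{456}&=(-23,-24,45),\\
3\bw_{135}&=(0,-69,69), & 3\bw_{345}&=(-35,-36,69),\\
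3\bw_{0}&=(0,0,69), & 3\bw_{234}&=(-71,0,69).
\end{align*}
These are the vertices of the combinatorial cube defined by $x\le0$, $y\le0$, $z\le69$, $x+y+z\ge-2$, $33x+35y+34z\ge-69$ and $33x+34y+35z\ge0$.

\end{document}
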